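\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ew}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hG}{h_{\mathcal{G}}}
\newcommand{\PG}{P_{\mathcal{G}}}

\title[Exponential mixing and word counts]{Exponential Mixing and Word Counts for Subshifts with Few Forbidden Words}
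\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the pressure of a H\"older potential on the forbidden words generating a subshift is smaller than its pressure on the subshift, then there are finitely many ergodic equilibrium states, each exponentially weak Bernoulli up to a finite period. This strengthens a theorem of Wu and Zhang, which treats the zero potential and gives no rate of mixing. As an application, the ternary square-free and binary cube-free subshifts each have a unique measure of maximal entropy, and it is Bernoulli. The number of ternary square-free words of length $n$ is asymptotic to $c\lambda^n$, as conjectured by Noonan and Zeilberger.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and main result}
Equilibrium states are the invariant measures that maximize entropy plus the integral of a potential. For the zero potential they are the measures of maximal entropy (MMEs). On a subshift of finite type, a H\"older potential has finitely many ergodic equilibrium states, and each mixes exponentially up to a period. We ask how much of this survives when infinitely many words are forbidden.

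Buzzi~\cite{Buzzi} proved that a subshift of quasi-finite type has finitely many ergodic MMEs, each Bernoulli up to a finite period. He asked whether finiteness still holds if one assumes only that the minimal forbidden words grow more slowly than the language. Wu and Zhang~\cite{WZ} showed that it does. They introduced the infimum $\hG(\Sigma)$ of the growth rates of all sets of forbidden words generating $\Sigma$, and obtained both of Buzzi's conclusions whenever $\hG(\Sigma)<\htop(\Sigma)$.

Their argument rests on exchanging words of equal length, which is tied to the zero potential, and it yields no rate of mixing. The usual route to a rate is a Markov coding. That route is obstructed here, since these subshifts may have no periodic points.

In Section~\ref{sec:prelim} we define the pressure of generating forbidden words $\PG(\Sigma,\phi)$, which equals $\hG(\Sigma)$ when $\phi=0$. Our main result is the following.

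\begin{maintheorem}\label{thm:A}
Let $\Sigma$ be a subshift over a finite alphabet, and let $\phi$ be a H\"older potential with $\PG(\Sigma,\phi)<P(\Sigma,\phi)$. Then $\phi$ has only finitely many ergodic equilibrium states, and each is exponentially weak Bernoulli up to a finite period. In particular, up to that period, each is Bernoulli and has exponential decay of correlations for H\"older observables.
\end{maintheorem}

Theorem~\ref{thm:A} contains the main theorem of \cite{WZ} (Corollary~\ref{cor:WZ}). The exponential rate is new even for $\phi=0$. The same method counts words. For a set $\cF$ of forbidden words, let $h_\cF$ be its exponential growth rate, and let $a_n$ be the number of words of length $n$ with no factor in $\cF$.

\begin{maintheorem}\label{thm:B}
If $\cF$ generates $\Sigma$ and $h_\cF<h=\htop(\Sigma)$, then $\sum_n a_nz^n$ extends meromorphically from $|z|<e^{-h}$ to $|z|<e^{-(h+h_\cF)/2}$.
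\end{maintheorem}

Our applications concern the subshifts $\Sigma^{(d)}_\beta$ and $\Sigma^{(d)}_{\beta^+}$ of sequences on $d$ letters that avoid powers of exponent $\ge\beta$ and $>\beta$, respectively. They address two open problems.

\begin{question}[{Climenhaga \cite[Sections 2.2 and 2.3]{Cl25}}]\label{q:Cl}
Does every power-free subshift of positive entropy have a unique MME? Is this measure Bernoulli?
\end{question}

\begin{question}[conjectured by Noonan and Zeilberger \cite{NZ}]\label{q:NZ}
Is the number of ternary square-free words of length $n$ asymptotic to $c\lambda^n$ for some constants $c,\lambda>0$?
\end{question}

\begin{maintheorem}\label{thm:C}
Suppose that $d\ge3$ and $\beta\ge2$, or that $d=2$ and $\beta\ge3$. Let $\Sigma$ be $\Sigma^{(d)}_\beta$ or $\Sigma^{(d)}_{\beta^+}$, and put $h=\htop(\Sigma)$. Then $\Sigma$ has a unique MME. This measure is exponentially weak Bernoulli with period $1$, and hence Bernoulli. Moreover, there are $c>0$ and $0<\theta<1$ such that the number of power-free words of length $n$ is
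\[
a_n=c\,e^{nh}\bigl(1+O(\theta^n)\bigr).
\]
\end{maintheorem}

This settles Question~\ref{q:NZ}, and it settles Question~\ref{q:Cl} in the stated range.

\subsection{Related work}
Hofbauer and Keller~\cite{HK} used quasi-compact transfer operators to prove exponential mixing for piecewise monotonic maps. Buzzi~\cite{Buzzi} continued the zeta function of a subshift of quasi-finite type meromorphically, and remarked that his theory accommodates weights. Climenhaga~\cite{Cl18} obtained exponential decay of correlations from non-uniform specification, by way of a Markov tower. Theorem~\ref{thm:A} needs neither specification nor transitivity.

Pavlov~\cite{Pavlov} proved uniqueness and the $K$-property of the MME under an explicit smallness condition on $\cF$. It applies to power-free subshifts with $\beta>3$ and $d$ large \cite{Cl25}, and in that range Wu and Zhang~\cite{WZ} deduced the Bernoulli property. Climenhaga~\cite{Cl25} proved uniqueness for all $d\geq2$ and $\beta>12$. None of these results covers square-free or cube-free sequences.

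On the enumerative side, Bui and Rosenfeld~\cite{BR} proved $e^{nh}\le a_n\le Ce^{nh}$ under an explicit numerical condition and applied it to power-free languages. Richard and Grimm~\cite{RG} studied the ternary square-free generating function numerically. Petrova and Shur~\cite{PS} and Rukavicka~\cite{Ruk} showed that extendable words can be joined in many power-free languages, not including the ternary square-free one. The longest-match step in Lemma~\ref{lem:attach} and the use of a spare letter in Section~\ref{sec:easy} are adapted from \cite{Ruk}. The description of ternary square-free words by distances between palindromes comes from Shur~\cite{Shur}.

\subsection{Proof strategy}
We let the transfer operator act on functions of \emph{finite} admissible words, normed by a weighted $\ell^2$ sum of their increments. Its powers satisfy an operator renewal equation, of the kind used by Sarig~\cite{Sarig}. The equation is an inclusion--exclusion over overlapping forbidden words, related to the clusters of Goulden and Jackson~\cite{GJ} and the chains of Anick~\cite{Anick}. The central observation is that the pressure gap makes the renewal kernel Hilbert--Schmidt beyond the critical circle. The analytic Fredholm theorem then expands the powers of the operator into finitely many terms and an exponentially small error (Section~\ref{sec:operator}).

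Section~\ref{sec:eq} connects an arbitrary ergodic equilibrium state to this expansion. We combine the relative entropy argument of Ledrappier~\cite{Led} with a limit in the manner of Patterson~\cite{Pat}, and then derive finiteness and mixing. Section~\ref{sec:zero} shows that uniqueness and exact asymptotics follow if typical pasts can be joined to typical futures by words of coprime length differences. Section~\ref{sec:app} constructs such words for power-free subshifts.

\section{Preliminaries}\label{sec:prelim}

Let $\cA$ be a finite alphabet and $\sigma$ the left shift. For a sequence $x$ we write $x_{[i,j)}=x_i\cdots x_{j-1}$, $x^-=(x_i)_{i<0}$ and $x^+=(x_i)_{i\ge0}$. If $\mu$ is a measure on $\cA^\Z$, then $\mu^-$ and $\mu^+$ are the laws of $x^-$ and $x^+$. The empty word is $\ew$, and $[t]$ is the cylinder of sequences with $x_{[0,|t|)}=t$. The word $s$ without its last letter is $\hat s$, and the reversal of $s$ is $s^R$.

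Given a set $\cF$ of nonempty words, call a finite or infinite word \emph{free} if it has no factor in $\cF$. The set $\cF$ \emph{generates} the subshift $\Sigma$ if $\Sigma$ is the set of free bi-infinite words. Let $\cD$ be the set of free finite words and $\Omega$ the set of free right-infinite words. Put $\cD_n=\cD\cap\cA^n$ and $\cF_n=\cF\cap\cA^n$, so that $a_n=\#\cD_n$.

A \emph{H\"older potential} is a real H\"older function $\phi$ on $\cA^\Z$. Every H\"older function on $\Sigma$ extends to one. Let $S_n\phi$ denote its Birkhoff sums and $P(\Sigma,\phi)$ its topological pressure on $\Sigma$. An \emph{equilibrium state} is an invariant probability measure $\mu$ on $\Sigma$ with $h_\mu+\int\phi\,d\mu=P(\Sigma,\phi)$. Ergodic ones exist \cite[Chapter~9]{Walters}. Define
\[
P_\cF(\phi)=\limsup_{n\to\infty}\frac1n\log\sum_{v\in\cF_n}\sup_{[v]}e^{S_n\phi},
\qquad
\PG(\Sigma,\phi)=\inf_{\cF\text{ generates }\Sigma}P_\cF(\phi).
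\]
Thus $h_\cF=P_\cF(0)$ and $\hG(\Sigma)=\PG(\Sigma,0)$.

Throughout, $C\geq1$ and $\theta\in(0,1)$ denote constants that may change from line to line. They do not depend on the words, lengths or test functions being estimated.

An invariant measure $\mu$ is \emph{exponentially weak Bernoulli with period $p$} if there is a partition $\Sigma_0,\dots,\Sigma_{p-1}$ (mod $\mu$), permuted cyclically by $\sigma$, such that each $\mu_i=p\,\mu|_{\Sigma_i}$ satisfies
\begin{equation}\label{eq:wb}
\sum_{v\in\cA^r}\sum_{v'\in\cA^{r'}}\Bigl|\mu_i\bigl(x_{[-r,0)}=v,\ x_{[n,n+r')}=v'\bigr)-\mu_i\bigl(x_{[-r,0)}=v\bigr)\,\mu_i\bigl(x_{[n,n+r')}=v'\bigr)\Bigr|\le C\theta^n
\end{equation}
for all $r,r',n\ge1$. The partition into $p$-blocks is then a weak Bernoulli generator for $(\mu_i,\sigma^p)$, so this system is Bernoulli by the theorem of Friedman and Ornstein~\cite{FO}. Approximating H\"older observables by functions of finitely many coordinates shows that their correlations under $(\mu_i,\sigma^p)$ decay exponentially.

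From now on we fix $\cF$ generating $\Sigma$ with $P_\cF(\phi)<P(\Sigma,\phi)$. After subtracting a constant, $P(\Sigma,\phi)=0$. After adding a H\"older coboundary \cite[Lemma~1.6]{Bowen}, $\phi$ depends only on $x^+$. Neither change affects the gap or the equilibrium states. Fix $\alpha>0$ such that $\phi$ varies by at most $Ce^{-\alpha n}$ on cylinders of length $n$.

Extend $\phi$ to nonempty finite words by $\phi(t)=\phi(taaa\cdots)$, where $a$ is a fixed letter. Put
\[
w(t)=\exp\sum_{i<|t|}\phi(t_{[i,|t|)}),\qquad w(\ew)=1,\qquad Z_n=\sum_{t\in\cD_n}w(t).
\]
Then $C^{-1}w(t)w(s)\le w(ts)\le Cw(t)w(s)$ for all words $t,s$. For any fixed $\gamma$ with $0<\gamma<-P_\cF(\phi)$,
\begin{equation}\label{eq:gap}
\sum_{v\in\cF_n}w(v)\le Ce^{-\gamma n}.
\end{equation}

\begin{lemma}\label{lem:Z}
For every $\eps>0$ we have $Z_n\le C_\eps e^{\eps n}$.
\end{lemma}

\begin{proof}
Let $Z_k'$ be the sum of $w$ over the words of length $k$ that occur in $\Sigma$. Then $\frac1k\log Z'_k\to0$. By compactness, for each $k$ there is $r$ such that the middle $k$ letters of every word of $\cD_{k+2r}$ occur in $\Sigma$. Cutting a word of $\cD_n$ into blocks of length $k$ and two ends of length at most $r+k$ gives $Z_n\le C_k(CZ_k')^{n/k}$, with $C$ independent of $k$. Now take $k$ large.
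\end{proof}

We use the Shannon--McMillan--Breiman theorem for the windows $[0,n)$, $[-n,0)$ and $[-2n,n)$; see \cite{Lind} for the last. We also use the analytic Fredholm theorem.

\begin{lemma}[{\cite[Appendix C]{DZ}}]\label{lem:fredholm}
Let $R(z)$ be a holomorphic family of compact operators on a Hilbert space, defined on a disc centred at $0$, with $R(0)=0$. Then $(I-R(z))^{-1}$ is meromorphic on that disc, and the coefficients of its principal parts have finite rank.
\end{lemma}

\section{The transfer operator on finite words}\label{sec:operator}

For $f:\cD\to\mathbb C$ define
\[
Lf(s)=\sum_{a\in\cA:\ as\in\cD}e^{\phi(as)}f(as).
\]
For $t,s\in\cD$, put $H_t(s)=w(ts)/(w(t)w(s))$ if $ts\in\cD$, and $H_t(s)=0$ otherwise. Then
\[
L^nf(s)=\sum_{t\in\cD_n}w(t)H_t(s)f(ts).
\]
Here and below, terms involving a word that is not free are omitted.

Let $\nabla f(s)=f(s)$ for $|s|\le1$, and $\nabla f(s)=f(s)-f(\hat s)$ for $|s|\ge2$. For $0<\delta<\delta_0:=\min\{\alpha,\gamma/2\}$, let $\cH_\delta$ be the Hilbert space with norm
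\[
\|f\|_\delta^2=\sum_{s\in\cD}w(s)\,e^{2\delta|s|}\,|\nabla f(s)|^2 .
\]
The functions whose gradient has finite support are bounded and form a dense subspace. Since $f(v)$ is the sum of $\nabla f$ over the nonempty prefixes of $v\neq\ew$, point evaluations are continuous. If $\one_v$ is the indicator of the words with prefix $v\ne\ew$, then
\begin{equation}\label{eq:basic}
\bigl\||f|\bigr\|_\delta\le\|f\|_\delta
\qquad\text{and}\qquad
\|f\one_v\|_\delta\le C^{|v|}\|f\|_\delta .
\end{equation}

For $t\in\cD$, let $\mathcal K(t)$ be the set of nonempty $s\in\cD$ with $t\hat s\in\cD$ and $ts\notin\cD$. For such $s$, the word $ts$ ends with a word of $\cF$ that is longer than $s$. The H\"older property gives
\begin{equation}\label{eq:gradH}
|\nabla H_t(s)|\le Ce^{-\alpha|s|}+C\,\one_{\{s\in\mathcal K(t)\}}.
\end{equation}

Put $B_0=I$, and for $n\ge1$ define
\[
R_nf(s)=\sum_{t\in\cD_n}w(t)H_t(s)\nabla f(t),\qquad
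B_nf(s)=\sum_{t\in\cD_n}w(t)H_t(s)\bigl(f(ts)-f(t)\bigr).
\]
For $1\le k\le n$ we have $L^{n-k}R_kf(s)=\sum_{t\in\cD_n}w(t)H_t(s)\nabla f(t_{[0,k)})$. Summing over $k$ gives the renewal equation
\begin{equation}\label{eq:renewal}
L^n=B_n+\sum_{k=1}^nL^{n-k}R_k\qquad(n\ge0).
\end{equation}

\begin{lemma}\label{lem:R}
For every $\eps>0$, the Hilbert--Schmidt norm of $R_n$ on $\cH_\delta$ is at most $C_\eps e^{(\eps-\delta)n}$.
\end{lemma}

\begin{proof}
Use the orthonormal basis of functions whose gradient is supported on one word. The square of the norm is $e^{-2\delta n}\sum_{t\in\cD_n}w(t)\|H_t\|_\delta^2$. By Lemma~\ref{lem:Z} and $\delta<\alpha$, the first term of \eqref{eq:gradH} contributes at most $CZ_n$ to the sum.

If $s\in\mathcal K(t)$, then $ts=qv$, where $v\in\cF$ and $q\in\cD_j$ for some $j<n$. The pair $(q,v)$ determines $(t,s)$. So the second term contributes at most
\[
C\sum_{j<n}Z_j\sum_{v\in\cF}w(v)e^{2\delta|v|}.
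\]
The inner sum converges by \eqref{eq:gap}, because $2\delta<\gamma$. Lemma~\ref{lem:Z} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:B}
For each $\delta\in(0,\delta_0)$ there is $\delta'\in(0,\delta)$ such that $\|B_nf\|_{\delta'}\le Ce^{-\delta n/3}\|f\|_\delta$ for all $n\geq0$.
\end{lemma}

\begin{proof}
Put $b=\|\phi\|_\infty+1$ and $\eta=\min\{1,\delta/(2b)\}$. Choose $\delta'>0$ with $3\delta'<\min\{\eta\gamma,\delta/2\}$. Let $n\ge1$. Then $B_nf(\ew)=0$, and for $s\ne\ew$,
\[
\nabla B_nf(s)=\sum_{t\in\cD_n}w(t)\Bigl[H_t(s)\nabla f(ts)+\nabla H_t(s)\bigl(f(t\hat s)-f(t)\bigr)\Bigr].
\]
We apply the Cauchy--Schwarz inequality in $t$, together with
\[
|f(t\hat s)-f(t)|^2\le|s|\sum_{s=qr,\ q,r\ne\ew}|\nabla f(tq)|^2 .
\]
This gives
\begin{equation}\label{eq:Bsplit}
\|B_nf\|_{\delta'}^2\le CZ_n\Bigl(e^{-2\delta n}\|f\|_\delta^2+\sum_{t\in\cD_n}\sum_{q\ne\ew}w(tq)\,|\nabla f(tq)|^2\,W(t,q)\Bigr),
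\end{equation}
where
\[
W(t,q)=\sum_{r\ne\ew}w(r)\,e^{3\delta'|qr|}\,|\nabla H_t(qr)|^2 .
\]

Fix $t,q$ and put $N=|tq|$. The first term of \eqref{eq:gradH} contributes at most $C$ to $W(t,q)$. If $qr\in\mathcal K(t)$, then $vr\in\cF$ for one of the $N$ nonempty suffixes $v$ of $tq$, and $w(r)\le Ce^{\|\phi\|_\infty N}w(vr)$. Hence the total weight of such words $r$ of length $l$ is at most
\[
\min\{Z_l,\ Ce^{bN-\gamma l}\}\le Z_l^{1-\eta}\bigl(Ce^{bN-\gamma l}\bigr)^{\eta}\le C_\eps\,e^{\delta N/2-\eta\gamma l+\eps l}.
\]
Summing over $l$, with $\eps$ small, gives $W(t,q)\le Ce^{\delta N}$. The double sum in \eqref{eq:Bsplit} is therefore at most $Ce^{-\delta n}\|f\|_\delta^2$, and Lemma~\ref{lem:Z} applies.
\end{proof}

\begin{proposition}\label{prop:expansion}
Let $\delta\in(0,\delta_0)$, and let $\delta'$ be as in Lemma~\ref{lem:B}. There are a finite subset $\Lambda\ni1$ of the unit circle, an integer $j_*$, and bounded finite-rank operators $\Pi_{\zeta,j}:\cH_\delta\to\cH_{\delta'}$ such that
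\begin{equation}\label{eq:expansion}
L^n=\sum_{\zeta\in\Lambda}\sum_{j=0}^{j_*}n^j\zeta^n\,\Pi_{\zeta,j}+E_n,
\qquad \|E_nf\|_{\delta'}\le C\theta^n\|f\|_\delta .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:R}, $R(z)=\sum_{n\ge1}z^nR_n$ is holomorphic and compact on $\cH_\delta$ for $|z|<e^\delta$. By Lemma~\ref{lem:B}, $B(z)=\sum_{n\geq0} z^nB_n:\cH_\delta\to\cH_{\delta'}$ is holomorphic for $|z|<e^{\delta/3}$. By \eqref{eq:renewal}, the operators $L^n$ are the Taylor coefficients of
\begin{equation}\label{eq:G}
G(z)=B(z)\,(I-R(z))^{-1}.
\end{equation}
Lemma~\ref{lem:fredholm} shows that $G$ is meromorphic for $|z|<e^{\delta/3}$, with principal parts of finite rank.

If $f$ is bounded, then $|L^nf(s)|\le C\|f\|_\infty Z_n$, so $G(z)f(s)$ is holomorphic for $|z|<1$. By density, $G$ has no pole in the open unit disc. Subtract the principal parts at the finitely many poles on the unit circle, and apply Cauchy's estimate on a slightly larger circle.
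\end{proof}

\section{Equilibrium states}\label{sec:eq}

For $x\in\Omega$ put $f(x)=\lim_lf(x_{[0,l)})$ whenever the limit exists. Call a finite measure $\nu$ on $\Omega$ \emph{tame} if, for every $\eps>0$, we have $\nu[t]\le C_\eps e^{\eps|t|}w(t)$ for all $t$. In that case the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:trace}
\int\sum_{l}|\nabla f(x_{[0,l)})|\,d\nu\le\sum_lC_\eps e^{(\eps-\delta) l}Z_l^{1/2}\,\|f\|_\delta\le C\|f\|_\delta .
\end{equation}
So each $f\in\cH_\delta$ has boundary values $\nu$-a.e., and $\int|f|\,d\nu\le C\|f\|_\delta$.

Fix an ergodic equilibrium state $\mu$. By the Shannon--McMillan--Breiman and Birkhoff theorems,
\[
\frac1n\log\frac{\mu[x_{[0,n)}]}{w(x_{[0,n)})}\to0\quad\text{a.e.}
\]
By Egorov's theorem, $\mu^+$ is therefore a countable sum of tame measures. Let $\tilde\mu$ be a finite measure on $\Omega$ whose null sets are the sets $N$ with $\mu^+\{y:vy\in N\}=0$ for all $v\in\cD$. Prefixing a fixed word preserves tameness. Hence the following statements hold $\tilde\mu$-a.e.\ for each $f\in\cH_\delta$:
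\begin{itemize}
\item the boundary value $f(x)$ exists;
\item $Lf(x)=\sum_{ax\in\Omega}e^{\phi(ax)}f(ax)$;
\item $E_nf(x)\to0$ exponentially fast.
\end{itemize}

Apply Proposition~\ref{prop:expansion} for one fixed $\delta$, and call the resulting exponent $\delta_1$. This gives finitely many functions
\[
u_j=|\Pi_{1,j}1|\in\cH_{\delta_1}\qquad(0\le j\le j_*),
\]
which do not depend on $\mu$. For $0<z<1$, let $U_z=\sum_nz^nL^n1$. This function is defined everywhere on $\cD\cup\Omega$ and is bounded. It satisfies $U_z\ge1$ and $U_z=1+zLU_z$.

\begin{lemma}\label{lem:identify}
There is $k\ge1$ such that $U_z(y)$ has a pole of order $k$ at $z=1$ for $\mu^+$-a.e.\ $y$. The function $u=u_{k-1}$ is positive $\mu^+$-a.e.\ and satisfies $Lu=u$ $\tilde\mu$-a.e. For $\mu^+$-a.e.\ $y$ and every $v\in\cD_n$ with $vy\in\Omega$,
\begin{equation}\label{eq:conditional}
\mu\bigl(x_{[-n,0)}=v\mid x^+=y\bigr)=e^{S_n\phi(vy)}\,\frac{u(vy)}{u(y)} .
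\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:expansion}, for $\tilde\mu$-a.e.\ $y$ the function $z\mapsto U_z(y)$ is meromorphic near $1$. Let $k(y)\in\{0,\dots,j_*+1\}$ be the order of its pole there. Since $U_z(y)\ge ze^{\phi(ay)}U_z(ay)$, we have $k(ay)\le k(y)$. By ergodicity, $k(y)$ equals a constant $k$ for $\mu^+$-a.e.\ $y$. It follows that $k(y)\le k$ for $\tilde\mu$-a.e.\ $y$. Thus $U=\lim_{z\uparrow1}(1-z)^kU_z$ is finite $\tilde\mu$-a.e.\ and positive $\mu^+$-a.e.

Put $J(a|y)=\mu(x_{-1}=a\mid x^+=y)$. Let $J_z(a|y)=ze^{\phi(ay)}U_z(ay)/U_z(y)$ if $ay\in\Omega$, and $J_z(a|y)=0$ otherwise. Then $\sum_aJ_z(a|y)\le1$. The function $\log U_z$ is bounded and $\mu$ is invariant, so
\[
\int\sum_aJ(a|y)\log\frac{J(a|y)}{J_z(a|y)}\,d\mu^+(y)=-h_\mu-\int\phi\,d\mu-\log z=-\log z .
\]
The integrand is the relative entropy of a probability vector with respect to a sub-probability vector. It is nonnegative and lower semicontinuous, and it vanishes only when the two vectors agree. Letting $z\uparrow1$ and using Fatou's lemma, we obtain
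\[
J(a|y)=e^{\phi(ay)}U(ay)/U(y)\qquad(ay\in\Omega)
\]
for $\mu^+$-a.e.\ $y$.

If $k=0$, then $U=1+LU$, so these numbers sum to less than $1$. This is impossible. Hence $k\ge1$, and $\tilde\mu$-a.e.\ we have $LU=U$ and $U=(k-1)!\,u_{k-1}$.

Iterating the formula for $J$ proves \eqref{eq:conditional} for the words $v$ of positive conditional probability. Since $L^nu=u$, the right side of \eqref{eq:conditional} sums to $1$ over $v$. So it vanishes for all other $v$.
\end{proof}

Let $Mg(y)=\sum_aJ(a|y)g(ay)$. On $L^2(\mu^+)$ this is the adjoint of $g\mapsto g\circ\sigma$. For $|\zeta|=1$, let $Q_\zeta$ be the orthogonal projection onto
\[
\ker(M-\zeta)=\{g:g\circ\sigma=\bar\zeta g\}.
\]
By ergodicity, $Q_1g=\int g\,d\mu^+$. Call $f\in\cH_\delta$ \emph{dominated} if $|f|\le cu$ $\tilde\mu$-a.e.\ for some constant $c$. For such $f$, formula \eqref{eq:conditional} gives
\begin{equation}\label{eq:conj}
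L^nf=u\,M^n(f/u)\qquad\mu^+\text{-a.e.}
\end{equation}

The function $1/u$ need not be integrable. Part (ii) of the next lemma replaces its integrability.

\begin{lemma}\label{lem:dominated}
Let $\delta\in(0,\delta_0)$, and let $f\in\cH_\delta$ be dominated.
\begin{enumerate}
\item[(i)] The terms of \eqref{eq:expansion} with $j\ge1$ vanish $\tilde\mu$-a.e., and $E_nf$ is dominated. Moreover, $\Pi_{\zeta,0}f=u\,Q_\zeta(f/u)$ $\mu^+$-a.e.\ for $\zeta\in\Lambda$, and $Q_\zeta(f/u)=0$ for $\zeta\notin\Lambda$.
\item[(ii)] We have $\int|f|/u\,d\mu^+\le C\|f\|_\delta$, where $C$ depends on $\mu$ and $\delta$ but not on $f$ or $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $\tilde\mu$-a.e.\ $x$ we have $|L^nf(x)|\le cu(x)$ for all $n$, and $E_nf(x)\to0$. A bounded sequence of the form $\sum c_{\zeta,j}n^j\zeta^n$ has $c_{\zeta,j}=0$ for $j\ge1$. Consequently
\[
\Pi_{\zeta,0}f(x)=\lim_{n\to\infty}\frac1n\sum_{i<n}\zeta^{-i}L^if(x),
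\]
and the same limit is $0$ when $\zeta\notin\Lambda$. In particular $|\Pi_{\zeta,0}f|\le cu$, so $|E_nf|\le(1+\#\Lambda)cu$. The formulas for $Q_\zeta$ follow from \eqref{eq:conj} and the mean ergodic theorem for the contraction $\zeta^{-1}M$.

(ii) Fix a nonzero tame measure $\nu\le\mu^+$. Then $0<\int u\,d\nu<\infty$. Apply (i) to $|f|$, and use \eqref{eq:trace} and \eqref{eq:basic}:
\[
\int u\,d\nu\cdot\int\frac{|f|}u\,d\mu^+=\int\Pi_{1,0}|f|\,d\nu\le C\|f\|_\delta .\qedhere
\]
\end{proof}

In the rest of this section, $\Lambda$, $\Pi_{\zeta,j}$ and $E_n$ refer to Proposition~\ref{prop:expansion} with $\delta=\delta_1$, and $\delta_2$ is the resulting exponent.

\begin{theorem}\label{thm:finite}
There are only finitely many ergodic equilibrium states.
\end{theorem}

\begin{proof}
Let $\mu$, $u$ and $\nu$ be as above. Lemma~\ref{lem:dominated}(i), applied to $u\one_v$, gives
\[
\mu[v]=\ell_\mu\bigl(\Pi_{1,0}(u\one_v)\bigr),\qquad\text{where }\ \ell_\mu(g)=\int g\,d\nu\Big/\int u\,d\nu .
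\]
Here $u$ is one of $u_0,\dots,u_{j_*}$, and $\ell_\mu$ is a linear functional on the finite-dimensional range of $\Pi_{1,0}$. So the functions $v\mapsto\mu[v]$ all lie in one finite-dimensional vector space. Distinct ergodic measures are mutually singular, and hence linearly independent.
\end{proof}

The next lemma says that $J$ depends only weakly on distant coordinates.

\begin{lemma}\label{lem:memory}
The quantities $\eps_l=\sum_a\int\bigl|J(a|y)-\mu(x_{-1}=a\mid x_{[0,l)}=y_{[0,l)})\bigr|\,d\mu^+(y)$ satisfy $\eps_l\le C\theta^l$.
\end{lemma}

\begin{proof}
Fix a letter $a$, and put $f=\min\{L(u\one_a),u\}$ on $\cD$. By Proposition~\ref{prop:expansion} and \eqref{eq:basic}, $f\in\cH_{\delta_2}$. Its boundary values are $J(a|y)u(y)$ for $\mu^+$-a.e.\ $y$.

For $t\in\cD_l$ put $c(t)=f(t)/u(t)\in[0,1]$, with $0/0=0$. Define $g(s)=f(s)-c(s_{[0,l)})u(s)$ for $|s|\ge l$, and $g(s)=0$ for $|s|<l$. Then $g$ vanishes for $|s|\le l$. Also $|g|\le u$ and $|\nabla g|\le|\nabla f|+|\nabla u|$. Therefore $\|g\|_{\delta_2/2}\le Ce^{-\delta_2l/2}$, and Lemma~\ref{lem:dominated}(ii) yields
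\[
\int\bigl|J(a|y)-c(y_{[0,l)})\bigr|\,d\mu^+(y)\le Ce^{-\delta_2l/2}.
\]
Replacing $c$ by the conditional expectation of $J(a|\cdot)$ given $y_{[0,l)}$ at most doubles this error.
\end{proof}

\begin{theorem}\label{thm:mixing}
Every ergodic equilibrium state $\mu$ is exponentially weak Bernoulli with some period $p$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:dominated}(i), $Q_\zeta\one_v=0$ for all $v$ when $\zeta\notin\Lambda$. So the eigenvalues of $(\Omega,\mu^+,\sigma)$ form a finite group, say the $p$-th roots of unity. The eigenfunctions then span the functions that are constant on the atoms of a cyclic partition $\mathscr T=\{\Sigma_0,\dots,\Sigma_{p-1}\}$. We regard it as a partition of $\Sigma$.

For $n\geq0$, let $\mathscr B_n$ be the $\sigma$-algebra generated by the coordinates $x_i$ with $i\ge n$. Then $\mathscr T\subset\mathscr B_n$ (mod $\mu$), and $\mathbb E[g\mid\mathscr B_n]=(M^ng)\circ\sigma^n$ for $g\in L^2(\mu^+)$. For $s\in\cD_l$, Lemma~\ref{lem:dominated}(i) gives
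\[
M^n\bigl(\one_s-\mathbb E[\one_s\mid\mathscr T]\bigr)=E_n(u\one_s)/u .
\]
By Lemma~\ref{lem:dominated}(ii), \eqref{eq:expansion} and \eqref{eq:basic},
\begin{equation}\label{eq:short}
\sum_{s\in\cD_l}\bigl\|\mathbb E[\one_s\mid\mathscr B_n]-\mathbb E[\one_s\mid\mathscr T]\bigr\|_{L^1(\mu)}\le C^l\theta^n .
\end{equation}

For $v\in\cA^r$, write $\mu(v|\cdot)$ for the conditional probability that $x_{[-r,0)}=v$. Put
\[
\Delta_r=\sum_{v\in\cA^r}\bigl\|\mu(v|x^+)-\mu(v|x_{[0,l)})\bigr\|_{L^1(\mu)} .
\]
We have $\mu(av|x^+)=\mu(v|x^+)J(a|vx^+)$, and $\mu(av|x_{[0,l)})$ factors in the same way. By invariance and the triangle inequality, $\Delta_{r+1}\le\Delta_r+\eps_{r+l}$. Since $\Delta_0=0$, Lemma~\ref{lem:memory} gives $\Delta_r\le C\theta^l$ for all $r$.

Conditional expectations contract $L^1$, and $\sum_v\mu(v|x_{[0,l)})=1$. Combining these facts with \eqref{eq:short}, we get
\[
\sum_{v\in\cA^r}\bigl\|\mu(v|\mathscr B_n)-\mu(v|\mathscr T)\bigr\|_{L^1(\mu)}\le2\Delta_r+C^l\theta^n\le C\theta^l+C^l\theta^n .
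\]
Take $l=\lceil cn\rceil$ with $c>0$ small. The right side is then exponentially small in $n$, uniformly in $r$. Since $\Sigma_i\in\mathscr B_n$, the left side of \eqref{eq:wb} is at most $p$ times the sum just estimated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Combine Theorems~\ref{thm:finite} and~\ref{thm:mixing} with the remarks following \eqref{eq:wb}.
\end{proof}

\begin{corollary}\label{cor:WZ}
If $\hG(\Sigma)<\htop(\Sigma)$, then Theorem~\ref{thm:A} applies to every H\"older potential with $\sup\phi-\inf\phi<\htop(\Sigma)-\hG(\Sigma)$. In particular, $\Sigma$ has finitely many ergodic MMEs, each exponentially weak Bernoulli up to a finite period. Their average is invariant under all automorphisms of $\Sigma$.
\end{corollary}

\begin{proof}
We have $\PG(\Sigma,\phi)\le\hG(\Sigma)+\sup\phi$ and $P(\Sigma,\phi)\ge\htop(\Sigma)+\inf\phi$. As noted in \cite{WZ}, automorphisms permute the ergodic MMEs.
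\end{proof}

\section{The zero potential}\label{sec:zero}

Assume that $h_\cF<h=\htop(\Sigma)$, and take $\phi=-h$. Then $w(t)=e^{-h|t|}$ and $Z_n=a_ne^{-hn}\ge1$. Put $Z(z)=\sum_nZ_nz^n$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We have $Z_n=L^n1(\ew)$, and $B_nf(\ew)=0$ for $n\ge1$. So \eqref{eq:G} gives
\[
Z(z)=\bigl((I-R(z))^{-1}1\bigr)(\ew).
\]
This is meromorphic for $|z|<e^\delta$, by Lemmas~\ref{lem:fredholm} and~\ref{lem:R}. Here $\alpha$ is arbitrary, so $\delta$ may be any positive number below $(h-h_\cF)/2$.
\end{proof}

For a word $v$, let $W_v$ be the set of pairs $(x^-,y)$, consisting of a left-infinite and a right-infinite word, such that $x^-vy$ is free.

\begin{proposition}\label{prop:glue}
Suppose that for all ergodic MMEs $\mu,\nu$ there is a word $v$ with $(\mu^-\times\nu^+)(W_v)>0$.
\begin{enumerate}
\item[(i)] There is a unique MME $\mu$.
\item[(ii)] Let $p$ be its period, as constructed in Theorem~\ref{thm:mixing}. There are measurable maps $\kappa^\pm$ with values in $\Z/p\Z$ such that, for every word $v$, we have $\kappa^+(y)-\kappa^-(x^-)\equiv|v|$ for $(\mu^-\times\mu^+)$-a.e.\ $(x^-,y)\in W_v$.
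\item[(iii)] If $p=1$, then $Z_n=c+O(\theta^n)$ for some $c>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N\ge1$ be the order of the pole of $Z$ at $1$. For $0<z<1$, let $\lambda_z$ be the probability measure on $\cD$ given by $\lambda_z(t)=z^{|t|}w(t)/Z(z)$. The $\lambda_z$-probability of having a given prefix $t$, or a given suffix $t$, is at most $w(t)$.

\smallskip
\emph{Step 1: two limit measures.}
For bounded $f$ we have $|G(z)f(\ew)|\le\|f\|_\infty Z(z)$. By density, the functional $f\mapsto G(z)f(\ew)$ has a pole of order at most $N$ at $1$. Therefore
\[
m(f)=\lim_{z\uparrow1}G(z)f(\ew)/Z(z)
\]
is a bounded functional on each $\cH_\delta$. Since $Z(z)\to\infty$, it vanishes on indicators of single words and satisfies $m(Lf)=m(f)$.

The numbers $m(\one_t)\le w(t)$ thus define a tame probability measure $m^+$ on $\Omega$. By density and \eqref{eq:trace}, $m(f)=\int f\,dm^+$. The identity $m\circ L=m$ gives
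\[
m^+(vE)=w(v)\,m^+(E)\qquad\text{whenever }vE\subset\Omega .
\]
In particular, $\sigma^n_*m^+=(L^n1)\,m^+$.

The functions $L^n1$ have norm $1$ in $L^1(m^+)$. By \eqref{eq:expansion}, their Ces\`aro averages converge there to $\Pi_{1,0}1$. Hence $\rho=(\Pi_{1,0}1)\,m^+$ is an invariant probability measure. By martingale convergence, $\rho[x_{[0,n)}]/m^+[x_{[0,n)}]$ is bounded in $n$ for $\rho$-a.e.\ $x$. Since $m^+[t]\le e^{-h|t|}$, Fatou's lemma gives $h_\rho\ge h$. So the natural extension of $\rho$ is an MME. By Theorem~\ref{thm:finite}, some ergodic MME $\nu$ satisfies $\nu^+\ll m^+$.

Now reverse time. The suffix distributions of $\lambda_z$ converge to a probability measure $m^-$ on free left-infinite words. It satisfies
\begin{equation}\label{eq:conformal}
m^-(Ev)=w(v)\,m^-(E)\qquad\text{whenever all words of $Ev$ are free},
\end{equation}
and some ergodic MME $\mu$ satisfies $\mu^-\ll m^-$.

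\smallskip
\emph{Step 2: the pole is simple.}
By Step 1 and the hypothesis, $(m^-\times m^+)(W_v)=b>0$ for some $v$. Choose $t,t'$ independently according to $\lambda_z$. The probability that $tvt'$ contains a word of $\cF$ longer than $l$ is at most
\[
e^{h|v|}\sum_{n>l}(n+|v|)\,\#\cF_n\,e^{-hn},
\]
which is less than $b/2$ for large $l$. The probability that it contains no word of $\cF$ of length at most $l$ has a limit $\geq b$ as $z\uparrow1$. So for $z$ near $1$,
\[
\frac b3\le(\lambda_z\times\lambda_z)\{tvt'\in\cD\}\le\frac{C}{Z(z)^{2}}\sum_n(n+1)Z_nz^n=O\bigl((1-z)^{N-1}\bigr).
\]
Hence $N=1$. Put $c=\lim_{z\uparrow1}(1-z)Z(z)>0$.

\smallskip
\emph{Step 3: proof of (i) and (ii).}
Since $|U_z(s)|\le Z(|z|)$, we have $\Pi_{\zeta,j}1=0$ for $j\ge1$. So for every ergodic MME, Lemma~\ref{lem:identify} holds with the same function $u=\Pi_{1,0}1=\lim_{z\uparrow1}(1-z)U_z$. By the definition of $m^-$ and \eqref{eq:conformal},
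\[
u(s)=\frac{c\,m^-\{x^-\text{ ends with }s\}}{w(s)}=c\,m^-\{x^-:x^-s\text{ is free}\}\qquad(s\in\cD).
\]
By monotone convergence, $u(y)=c\,m^-\{x^-:x^-y\text{ is free}\}$ for $y\in\Omega$. Inserting this into \eqref{eq:conditional} and using \eqref{eq:conformal}, we find that every ergodic MME $\nu$ is given by
\[
d\nu(x^-,y)=\frac{c\,\one_\Sigma(x^-y)}{u(y)}\,dm^-(x^-)\,d\nu^+(y).
\]
In particular, $\nu^-\ll m^-$.

Let $\mu,\nu$ be ergodic MMEs and $v$ a word. Map $(x^-,y)\in W_v$ to the point with past $x^-v$ and future $y$. By $\mu^-\ll m^-$, \eqref{eq:conformal} and the last formula, this map sends $(\mu^-\times\nu^+)|_{W_v}$ to a measure that is absolutely continuous with respect to $\nu$. If $W_v$ has positive measure, then some past is generic for both $\mu$ and $\nu$. So $\mu=\nu$, which proves (i).

Put $\kappa=i$ on $\Sigma_i$, so that $\kappa\circ\sigma=\kappa+1$. Then $\kappa=\kappa^+(x^+)$ a.e. Approximating $\kappa$ by functions of finitely many coordinates and using $\kappa=\kappa\circ\sigma^{-n}+n$, we see that also $\kappa=\kappa^-(x^-)$ a.e. Part (ii) now follows from the absolute continuity just proved.

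\smallskip
\emph{Step 4: proof of (iii).}
Put $g_\zeta=\Pi_{\zeta,0}1$. Then $Z_n=\sum_\zeta\zeta^ng_\zeta(\ew)+O(\theta^n)$ and $g_1(\ew)=c$. Ces\`aro averaging gives $Lg_\zeta=\zeta g_\zeta$ and $|g_\zeta|\le u$ on $\cD$.

Let $\zeta\ne1$. By \eqref{eq:conj}, $g_\zeta/u\in\ker(M-\zeta)$, and this kernel is trivial because $p=1$. By uniqueness, $\mu^+=\rho=u\,m^+$. Hence $g_\zeta=0$ $m^+$-a.e. Finally, $|g_\zeta(\ew)|\le L^n|g_\zeta|(\ew)$ for all $n$, so
\[
|g_\zeta(\ew)|\le\lim_{z\uparrow1}(1-z)\,G(z)|g_\zeta|(\ew)=c\int|g_\zeta|\,dm^+=0 .\qedhere
\]
\end{proof}

\section{Applications}\label{sec:app}

Let $\beta>1$, and let $\Sigma$ be $\Sigma_\beta^{(d)}$ or $\Sigma_{\beta^+}^{(d)}$, assumed nonempty. A word of length $n$ with period $q$ is a \emph{forbidden power} if $n\ge\beta q$, respectively $n>\beta q$. The \emph{exponent} of a word is its length divided by its least period. Let $\cF$ consist of the forbidden powers that contain no shorter one. Then the free words are exactly the power-free words.

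The following estimate extends \cite[Proposition~2]{WZ}, which is the case $\phi=0$.

\begin{proposition}\label{prop:power}
Let $\phi$ be a H\"older potential, let $P=P(\Sigma,\phi)$, and let $A$ be the maximum of $\int\phi\,d\mu$ over invariant probability measures on $\Sigma$. Then $P_\cF(\phi)\le\frac1\beta P+(1-\frac1\beta)A$. In particular, Theorem~\ref{thm:A} applies whenever $A<P$.
\end{proposition}

\begin{proof}
Normalize as in Section~\ref{sec:prelim}, so that $A\le P=0$. The proof of Lemma~\ref{lem:Z} did not use the gap. Limits of empirical measures along long free words are invariant measures on $\Sigma$, so $w(s)\le C_\eps e^{(A+\eps)|s|}$ for $s\in\cD$. Each word of $\cF_n$ has the form $ts$, where $t$ and $s$ are free, $|t|\le n/\beta$, and $t$ determines $s$. Hence
\[
\sum_{v\in\cF_n}w(v)\le C_\eps\sum_{q\le n/\beta}e^{\eps q+(A+\eps)(n-q)}.\qedhere
\]
\end{proof}

From now on, $(d,\beta)$ is as in Theorem~\ref{thm:C}. Then $h>0$ by Brandenburg's theorem that ternary square-free and binary cube-free words grow exponentially \cite{Bran}. Proposition~\ref{prop:power} gives $h_\cF\le h/\beta<h$. It remains to verify the hypothesis of Proposition~\ref{prop:glue} and to show that $p=1$.

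\subsection{Joining typical points}
Call $y\in\Omega$ \emph{attachable} for $\mu$ if $\mu^-\{x^-:x^-y\text{ is free}\}>0$.

\begin{lemma}\label{lem:attach}
Let $\mu$ be an ergodic MME, and let $y\in\Omega$ and $j_0\ge0$ satisfy $\mu[y_{[0,j_0)}]>0$. Assume the following.
\begin{enumerate}
\item[$(*)$] If $x\in\Sigma\cap[y_{[0,j_0)}]$, and a forbidden power with period $q$ occupies the positions $[-l,m)$ of $x^-y$, where $l\ge1$ and $m>j_0$, then $q\le l$.
\end{enumerate}
Then $y$ is attachable for $\mu$.
\end{lemma}

\begin{proof}
Suppose first that there is a largest $j$ with $\mu[y_{[0,j)}]>0$. Let $x\in[y_{[0,j)}]$ lie in the support of $\mu$. A forbidden power in $x^-y$ would occupy positions $[-l,m)$ with $l\ge1$ and $m>j$. By $(*)$, the word $y_{[0,j+1)}$ would then occur in $x$ at position $-q$, contrary to the choice of $j$. So $x^-y$ is free.

Suppose now that every prefix of $y$ has positive measure. For $q\ge1$ put $k=\lceil q/2\rceil$. Let $A_q$ be the set of words in $\cD_{3q}$ that contain either $y_{[0,k)}$ or a factor of length $q+k$ with period $q$. In both cases $k$ consecutive letters are determined by their position and the remaining letters. So $\#A_q\le C_\eps e^{(h+\eps)5q/2}$ by Lemma~\ref{lem:Z}. By the Shannon--McMillan--Breiman theorem and the Borel--Cantelli lemma, for a.e.\ $x$ there is $R$ such that
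\begin{equation}\label{eq:typical}
x_{[-2q,q)}\notin A_q\qquad\text{for all }q>R .
\end{equation}

For a.e.\ $x$, every prefix of $y$ occurs in $x^+$. By \eqref{eq:typical}, $y$ itself does not occur. So we can choose $n\ge j_0$ such that the first nonnegative position $\tau$ of $y_{[0,n)}$ in $x$ exceeds $R$. We claim that $x_{(-\infty,\tau)}y$ is free.

If not, a forbidden power with period $q$ occupies $[\tau-l,\tau+m)$, with $l\geq1$ and $m>n$. By $(*)$, $q\le l$. Thus $y_{[0,n)}$ occurs in $x$ at $\tau-q$, and so $q>\tau>R$. If $m\ge k$, then $y_{[0,k)}$ occurs in $x$ at $\tau-q$. If $m<k$, then $l\ge2q-m\ge q+k$, so $x_{[\tau-q-k,\tau)}$ has period $q$. Both cases contradict \eqref{eq:typical}, and the claim follows. Some value of $\tau$ arises with positive probability, and $\mu$ is invariant. Hence $y$ is attachable.
\end{proof}

For $y,y'\in\Omega$, an \emph{$N$-bridge from $y$ to $y'$} is a free word that begins with $y_{[0,N)}$, ends with $(y'_{[0,N)})^R$, and has no prefix or suffix of length $\ge N$ with exponent greater than $\beta-\frac14$.

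\begin{lemma}\label{lem:bridge}
Let $\cY\subset\Omega$ be finite. Suppose that every ergodic MME has an attachable word in $\cY$. Suppose also that for all $y,y'\in\cY$ there are $N$-bridges from $y$ to $y'$ for arbitrarily large $N$. Then the hypothesis of Proposition~\ref{prop:glue} holds.

If, moreover, all words of $\cY$ are attachable for the unique MME, then there are maps $\kappa_1,\kappa_2:\cY\to\Z/p\Z$ such that, for all large $N$, every $N$-bridge $v$ from $y$ to $y'$ satisfies $|v|\equiv\kappa_2(y')-\kappa_1(y)$.
\end{lemma}

\begin{proof}
Let $\mu,\nu$ be ergodic MMEs. The time reversal of $\nu$ is also one. So there are $y,y'\in\cY$ and sets $E^-,E^+$, of positive measure for $\mu^-$ and $\nu^+$ respectively, such that $x^-y$ and $(y')^Rx^+$ are free for all $x^\pm\in E^\pm$. By Egorov's theorem we may shrink $E^\pm$ so that, for every $\eps>0$, the restricted measures give each cylinder of length $n$ at the origin mass at most $C_\eps e^{-(h-\eps)n}$.

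Let $v$ be an $N$-bridge from $y$ to $y'$. Suppose that $x^\pm\in E^\pm$ and that $x^-vx^+$ contains a forbidden power with period $q$. Say it has $l$ letters in $x^-$, $m$ letters in $v$ and $l'$ letters in $x^+$, and put $n=l+m+l'$. Its part in $v$ is a prefix or a suffix of $v$ with length $m\ge N$. Hence
\[
\max\{q,m\}\le\bigl(\beta-\tfrac14\bigr)q\le\bigl(1-\tfrac1{4\beta}\bigr)n .
\]

Fix $l,m,l',q$. The power is determined by any window of $q$ consecutive letters, and we may choose a window that contains, or lies in, the part in $v$. This leaves at most $C_\eps e^{(h+\eps)\max\{q-m,0\}}$ possibilities for the $l+l'$ letters outside $v$. The corresponding pairs $(x^-,x^+)$ have measure at most
\[
C_\eps\,e^{2\eps n-h(n-\max\{q,m\})}\le C_\eps\,e^{2\eps n-hn/(4\beta)} .
\]
For small $\eps$, the sum over all parameters with $n\ge N$ tends to $0$ as $N\to\infty$, uniformly in $v$. So $W_v\cap(E^-\times E^+)$ has positive measure when $N$ is large.

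For the second assertion, note that the unique MME is invariant under time reversal. For each word of $\cY$, choose $E^-$ and $E^+$ inside level sets of $\kappa^-$ and $\kappa^+$, and apply Proposition~\ref{prop:glue}(ii).
\end{proof}

We use the following classical facts about the Thue--Morse word $\mathbf t=01101001\cdots$ \cite[Chapter~2]{Loth}. It has no factor of exponent greater than $2$, and it is uniformly recurrent. Its set of factors is closed under reversal and under complementation, and $\mathbf t_{2i}\ne\mathbf t_{2i+1}$. Its prefix of length $4^k$ is a palindrome whose square occurs in $\mathbf t$. Finally, the ternary word
\[
\mathbf v=0120210121020120\cdots,\qquad\mathbf v_i=1+\mathbf t_i-\mathbf t_{i+1},
\]
is square-free.

\subsection{All cases except ternary squares}\label{sec:easy}

\begin{proof}[Proof of Theorem~\ref{thm:C} for $\Sigma\ne\Sigma_2^{(3)}$]
In each case we take $\cY=\{y\}$ and verify $(*)$ with $j_0=0$. We then construct, for arbitrarily large $N$, two $N$-bridges whose lengths differ by $1$. Lemmas~\ref{lem:attach} and~\ref{lem:bridge} give $p=1$, and Proposition~\ref{prop:glue} and Theorem~\ref{thm:mixing} complete the proof.

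\smallskip
\emph{Case 1: $d=2$.} Take $y=\mathbf t$. If $q>l$ in $(*)$, then $m\ge3q-l>2q$. So $\mathbf t$ has a prefix of exponent greater than $2$, which is false.

Let $N=4^k\ge16$ and $s=\mathbf t_{[0,N)}$. Then $ss$ is an $N$-bridge. In $s1s$, the word $10101$ occurs only at the centre. A factor with period $q$ that contains this occurrence has length at most $2q+3$, since otherwise it would contain a second one. Any other factor has at most two letters outside one copy of $s$, so its length is at most $2q+2$. A cube in $s1s$ would therefore have $q\le3$ and lie in the central factor $10010110\,1\,01101001$, which contains no such cube. The same length bounds show that long factors have exponent close to at most $2$. So $s1s$ is an $N$-bridge for large $N$.

\smallskip
\emph{Case 2: $d\ge3$.} Let $\mathbf u=\mathbf t$ if $d=3$, and $\mathbf u=\mathbf v$ if $d\ge4$. Then $\mathbf u$ is free and omits some letter $\#$. Take $y=\#\mathbf u$. If $q>l$ in $(*)$, then $m>q$, so $y_q=\#$, which is false.

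For large $N$, consider
\[
v=\#\,\mathbf u_{[0,N)}\,\#\,(\mathbf u_{[0,n)})^R\,\#,
\]
where $n\geq2N+1$ is such that $(\mathbf u_{[0,n)})^R$ does not begin with $\mathbf u_{[0,\lceil N/2\rceil)}$. Two occurrences in $\mathbf u$ of a word of length $\lceil N/2\rceil$ are at least that far apart. So two consecutive values of $n$ qualify.

A proper period of a prefix or suffix of $v$ must be a distance between two letters $\#$. By the choice of $n$, all prefixes and suffixes have exponent at most $7/4$. A forbidden power in $v$ would contain $\#$, hence at least two letters $\#$, and so would be a prefix or a suffix. Thus $v$ is free and is an $N$-bridge.
\end{proof}

\subsection{Ternary square-free words}
Now let $\Sigma=\Sigma_2^{(3)}$ over $\{0,1,2\}$, and let $V$ be the set of factors of $\mathbf v$. The facts about $\mathbf t$ recalled above imply the following.
\begin{itemize}
\item $V$ is closed under reversal and under the exchange $0\leftrightarrow2$.
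\item The words $010$ and $212$ are not in $V$.
\item The letter $1$ occurs in $\mathbf v$ only at odd positions. In particular, $1021\notin V$.
\item $\mathbf v$ is uniformly recurrent. Each factor has two occurrences, arbitrarily far to the right, whose distance is a power of $2$.
\end{itemize}
For a letter $a$, let $V_a$ be the image of $V$ under either permutation that sends $1$ to $a$. Long words of $V$ contain both $101\notin V_0$ and $121\notin V_2$. Hence $V_a\cap V_b$ is finite for $a\ne b$.

Put
\[
s=0201210201,\qquad\mathbf u=\mathbf v_3\mathbf v_4\cdots=021012102\cdots,\qquad y=s\mathbf u,
\]
and let $\cY$ consist of the six images $\pi y$ of $y$ under permutations $\pi$ of the letters. In $y$, the word $010$ occurs only at position $8$, and $1021$ occurs only at position $9$.

\begin{claim}\label{cl:sqfree}
The word $y$ is square-free.
\end{claim}

\begin{proof}
The words $y_{[0,12)}=020121020102$ and $\mathbf u$ are square-free. So a square in $y$ contains the unique occurrence of $1021$. Neither half can contain this occurrence, so the second half starts at position $10$, $11$ or $12$.

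If it starts at $10$, both halves begin with $021$. If it starts at $12$, both begin with $101$. Neither word occurs in $y_{[0,12)}$. If it starts at $11$, both halves begin with $21$, so the first half starts at position $4$. But $y_{[4,8)}=2102$, whereas $y_{[11,15)}=2101$.
\end{proof}

\begin{claim}\label{cl:forced}
In a point of $\Sigma$, every occurrence of $020121020$ extends to $01\cdot020121020\cdot102$. Moreover, $y$ satisfies $(*)$ with $j_0=12$.
\end{claim}

\begin{proof}
Both neighbouring letters must be $1$, which gives $1s$. Since $21s=(210201)^2$ and $1s2=(102012)^2$, the next letter on each side is $0$. The final $010$ must be followed by $2$. This proves the first assertion. It also shows that $s\notin V$, because $010\notin V$.

Let $x\in\Sigma\cap[y_{[0,12)}]$. Suppose that $x^-y$ has period $q>l\geq1$ on $[-l,m)$, where $m\geq2q-l$ and $m>12$.

If $l\ge2$, then the factor $010$ at position $-2$ recurs at $q-2$, so $q=10$. Since $m>12$, this gives $y_{[0,3)}=y_{[10,13)}$, that is, $020=021$. This is false.

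If $l=1$, then $y_{[0,m-q)}$ recurs at position $q$, and $m-q\ge\max\{q-1,13-q\}\ge6$. The word $y_{[0,6)}=020121$ does not occur at any position from $1$ to $10$, so $q\ge11$. Then $s$ occurs in $\mathbf u$, which is also false.
\end{proof}

The next claim uses one published computation: $e^h\ge1.30125$, due to Kolpakov~\cite{Kol}.

\begin{claim}\label{cl:marker}
Every ergodic MME gives positive measure to $[\pi y_{[0,12)}]$ for some permutation $\pi$.
\end{claim}

\begin{proof}
In a point of $\Sigma$, mark the positions $i$ with $x_i=x_{i+2}$. Since $abab$ and $abcabc$ are squares, consecutive marks are at distance $2$, $3$ or $4$. The marks and two adjacent letters determine the point. Up to a permutation of the letters, four patterns of distances correspond to the following words.
\[
\begin{array}{c|c|c}
\text{distances}&\text{word}&\text{forced extension}\\\hline
22&0201020&(0201)^2\\
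444&020120210201202&(02012021)^2\\
232423&0102012101201020121&(12010201210)^2\\
33&020121020&\text{Claim~\ref{cl:forced}}
\end{array}
\]
In the first three rows, the next letter is forced to be the one missing from the last palindrome. In the third row, the preceding letter is $2$, and the one before it is $1$ because $02\cdot010201=(0201)^2$. So the first three patterns never occur. By Claim~\ref{cl:forced}, it suffices to show that the points whose distance sequence also avoids $33$ have entropy less than $h$.

Assign to a distance word avoiding the four patterns its longest suffix among the eight states below. The table gives a weight $f$ for each state, and the state reached by appending each allowed distance.
\[
\begin{array}{c|cccccccc}
\text{state}&2&3&4&44&23&232&2324&23242\\\hline
f&1000&1111&1482&1098&1050&898&1198&519\\\hline
\text{append }2&-&2&2&2&232&-&23242&-\\
\text{append }3&23&-&3&3&-&23&3&-\\
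\text{append }4&4&4&44&-&4&2324&44&4
\end{array}
\]
Let $\xi=0.769$, so that $\xi^2<0.5914$, $\xi^3<0.455$ and $\xi^4<0.35$. For each state, sum $\xi^gf(\text{new state})$ over the allowed distances $g$. From left to right, these sums are at most
\[
996.5,\quad1110.1,\quad1481.3,\quad1097,\quad1049.8,\quad897.1,\quad1196.8,\quad518.7 .
\]
Each is at most the weight of its state. By induction on $k$, the sum of $\xi^{g_1+\dots+g_k}$ over admissible distance words $g_1\cdots g_k$ is bounded uniformly in $k$. So at most $Cn\xi^{-n}$ admissible distance words have sum $n$. The entropy in question is therefore at most $\log(1/\xi)<\log1.3004<h$.
\end{proof}

\begin{claim}\label{cl:junction}
For $a\ne b$, there is a square-free bi-infinite word whose left half has all its factors in $V_a$ and whose right half has all its factors in $V_b$. The positions of $a$ in the left half and those of $b$ in the right half have opposite parities.
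\end{claim}

\begin{proof}
By symmetry we may take $a=1$ and $b=0$. The word $\mathbf v$ contains $1012102$ and $1020120$. Hence $1012102\in V_1$ and $0121021\in V_0$. Extend the first word to the left within $V_1$, extend the second to the right within $V_0$, and overlap them along $012102$.

A square in the resulting word must contain the central factor $10121021$. If the first half of the square contains the initial $101$, then the second half lies in the $V_0$ part, although $101\notin V_0$. Otherwise the second half contains the final $1021$, while the first half lies in the $V_1$ part, although $1021\notin V_1$. So there is no square. The parities can be read from the overlap $012102$.
\end{proof}

\begin{claim}\label{cl:bridges}
Let $\pi,\pi'$ be permutations, and put $a=\pi(1)$ and $b=\pi'(1)$. For all large $N$ there is an $N$-bridge from $\pi y$ to $\pi'y$, of odd length if $a=b$ and of even length if $a\ne b$. If $a=b$, there are two such bridges whose lengths differ by a power of $2$.
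\end{claim}

\begin{proof}
By uniform recurrence, we can choose a square-free word $z$ that begins with $\pi\mathbf u_{[0,N)}$ and ends with $(\pi'\mathbf u_{[0,N)})^R$, as follows. If $a=b$, we take $z\in V_a$; there are two choices whose lengths differ by a power of $2$. If $a\ne b$, we take a factor of the word in Claim~\ref{cl:junction}, with its first $N$ letters in the left half and its last $N$ letters in the right half. In both cases $z=z_1z_2$ with $z_1\in V_a$ and $z_2\in V_b$, where $z_2=\ew$ if $a=b$. Put
\[
v=\pi(s)\,z\,\pi'(s)^R .
\]
The third letter of $z$ is $a$, and its third letter from the end is $b$. So $|z|$, and hence $|v|$, is odd if $a=b$ and even otherwise.

There is a constant $n_0$ such that, for $N\ge3n_0$, the word $\pi y_{[9,n_0)}$ occurs in $v$ only at position $9$. Indeed, this word begins with $\pi(1021)\notin V_a$. So any other occurrence starts in the last three letters of $z_1$ or later. Deleting its first three and last ten letters leaves a factor of $z_2$ that belongs to $V_a$. This is impossible for large $n_0$, since either $z_2=\ew$ or $V_a\cap V_b$ is finite.

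It follows that a square starting in $\pi(s)$ lies in the first $2n_0$ letters of $v$, contrary to Claim~\ref{cl:sqfree}. It also follows that a prefix of $v$ with period $q$ has length less than $q+n_0$. So prefixes of length at least $N$ have exponent at most $3/2$. The same arguments apply to $v^R$. Since $z$ is square-free, $v$ is an $N$-bridge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C} for $\Sigma=\Sigma_2^{(3)}$]
By Claims~\ref{cl:sqfree}--\ref{cl:marker} and Lemma~\ref{lem:attach}, every ergodic MME has an attachable word in $\cY$. By Claim~\ref{cl:bridges} and Lemma~\ref{lem:bridge}, Proposition~\ref{prop:glue} applies. The unique MME is invariant under permutations of the letters, so all words of $\cY$ are attachable for it.

Lemma~\ref{lem:bridge} and the last assertion of Claim~\ref{cl:bridges} show that $p$ divides a power of $2$. For each letter $a$, fix a permutation $\pi_a$ with $\pi_a(1)=a$. For large $N$, let $\ell_{ab}$ be the length of a bridge from $\pi_ay$ to $\pi_by$ given by Claim~\ref{cl:bridges}. By Lemma~\ref{lem:bridge},
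\[
\ell_{00}+\ell_{21}\equiv\ell_{01}+\ell_{20}\pmod p .
\]
The left side is odd and the right side is even, so $p$ is odd. Hence $p=1$. The theorem follows from Theorem~\ref{thm:mixing} and Proposition~\ref{prop:glue}(iii).
\end{proof}

\begin{remark}
Theorems~\ref{thm:A} and~\ref{thm:B} apply to every power-free subshift of positive entropy, by Proposition~\ref{prop:power}. Uniqueness of the MME is not proved here for $\beta<2$, or for $d=2$ and $\beta<3$. In those cases Question~\ref{q:Cl} remains open.
\end{remark}

\end{document}
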